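\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Dcal}{{\mathcal D}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\bfa}{{\mathbf a}}
\newcommand{\bfR}{{\mathbf R}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\tors}{{\textup{tors}}}
\newcommand{\Aut}{\operatorname{Aut}}
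\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Height bounds with exponents independent of the dimension]
{Lower bounds for the canonical height on abelian varieties with
exponents independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an arbitrary abelian variety over a number field~$K$, and
let $P\in A(\Kbar)$ be a nontorsion point of degree~$D$. We prove
Lehmer's inequality $\hhat(P)\ge c/D$ when $K(P)/K$ is Galois. If
some prime of good reduction ramifies in $\bigcap_m K(mP)$, we prove
that $\hhat(P)\ge cD^{-6}(\log 2D)^{-2}$, whatever the Galois group.
The exponent~$6$ drops to $2+1/\dim A$ if $A$ is geometrically simple
and the part of the discriminant supported on such primes is
exponentially large in~$D$. For points solvable by radicals we obtain
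the exponent~$13/4$. No assumption is made on the endomorphisms or on
the reduction of~$A$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

This paper establishes lower bounds for the canonical height that hold
on every abelian variety and whose exponents do not grow with the
dimension. Let $A\ne0$ be an abelian variety over a number field~$K$,
and let $\gamma\ge1$ be the least dimension of a simple factor of~$A$
over~$\Kbar$. For $P\in A(\Kbar)$ put
\[
  K_P=\bigcap_{m\ge1}K(mP).
\]
This field equals $K(P)$ unless two distinct conjugates of~$P$ differ
by a torsion point. Let $\Delta(P)$ be the absolute norm of the part
of the discriminant of $K_P/K$ that is supported on the primes of good
reduction of~$A$.

\begin{theorem}
\label{theorem:main}
Let $\hhat$ be the canonical height attached to a symmetric ample line
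bundle~$\Lcal$ on~$A/K$. There is a constant $c=c(A,K,\Lcal)>0$ such
that the following hold for every nontorsion point $P\in A(\Kbar)$,
where $D=[K(P):K]$.
\begin{enumerate}
\item[(a)]
If $\Delta(P)>1$, then
\[
  \hhat(P)\ge\frac{c}{(\log 2D)^2}
  \left(\frac{\min\{\log\Delta(P),D\}}{D^2}\right)^{2+1/\gamma}.
\]
\item[(b)]
If $P\in A(L)$ for a finite Galois extension $L/K$, then
\[
  \hhat(P)\ge\frac{c}{[L:K]}.
\]
\item[(c)]
If $P$ is defined over a solvable Galois extension of~$K$, then
\[
  \hhat(P)\ge cD^{-13/4}.
\]
\end{enumerate}
\end{theorem}

Up to the logarithmic factor, a single ramified prime of good
reduction therefore gives the exponent $4+2/\gamma\le6$. If
$\Delta(P)\ge\rho^D$ for a fixed $\rho>1$, the exponent is
$2+1/\gamma$.

The motivation is the abelian Lehmer conjecture of David and
Hindry~\cite{DavidHindry}, which also frames the height gap over
abelian extensions proved by Baker and Silverman~\cite{BS}.

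\begin{conjecture}
\label{conjecture:DH}
There is a constant $c(A,K,\Lcal)>0$ such that every nontorsion point
$P$ of degree~$D$ satisfies $\hhat(P)\ge cD^{-1/g_0}$, where $g_0$ is
the dimension of the Zariski closure of~$\ZZ P$.
\end{conjecture}

With complex multiplication the conjecture is known up to logarithms,
by an argument that lifts Frobenius to an endomorphism of~$A$. For an
arbitrary $A$ of dimension~$g$ the benchmark is Masser's exponent
$2g+1$, which gets worse as $g$ grows while the conjectured exponent
gets better. Table~\ref{table:history} lists the results closest to
ours.

\begin{table}[ht]
\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
Bound & Hypothesis & Source\\ \hline\hline
$cD^{-2g-1}(\log 2D)^{-2g}$ & none
  & Masser \cite{Masser,MasserLetter}; see also \cite{GRsmall}\\ \hline
$c_\epsilon D^{-1/g-\epsilon}$ & CM, $g_0=g$
  & David--Hindry \cite{DavidHindry}\\ \hline
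$c$ & $K(P)/K$ abelian & Baker--Silverman \cite{BS}\\ \hline
$cD^{-1}$ & $g=1$, $K(P)/K$ Galois
  & Galateau--Mah\'e \cite{GM}\\ \hline
\end{tabular}
\medskip
\caption{Earlier lower bounds for $\hhat(P)$}
\label{table:history}
\end{center}
\end{table}

Theorem~\ref{theorem:main}(b) extends the theorem of Galateau and
Mah\'e to all dimensions. Its analogue for the multiplicative group is
due to Amoroso and David~\cite{AD}, and Galois points on abelian
varieties have also been studied by Kumar and Sahoo~\cite{KS}. For
bounds that rely on a place with special reduction, see Plessis and
Sahoo~\cite{PS} for degenerate places and Mello~\cite{Mello} for
supersingular places of elliptic curves.

Theorem~\ref{theorem:main} falls short of
Conjecture~\ref{conjecture:DH} in two ways. It does not reach the
exponent $1/g_0$, except in part~(b) when $g_0=1$. It also gives
nothing new if $K_P/K$ is unramified at all primes of good reduction
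and has a very large nonsolvable Galois closure.

The proof in~\cite{BS} produces a point that reduces to the origin at
all places above a large prime, and then applies a Liouville
inequality. That inequality has an additive error depending on~$A$,
so it cannot detect a congruence that holds at only a small proportion
of the places. Our main tool removes this error. For $Q\ne O$, let
$\lambda(Q)$ be the sum, over all finite places of good reduction and
with the usual weights, of minus the logarithm of the distance from
$Q$ to~$O$ (see Section~\ref{section:notation}).

\begin{theorem}
\label{theorem:gcd}
There is a constant $c=c(A,K,\Lcal)>0$ such that if $Q\in A(\Kbar)$
is nontorsion and $0<\lambda\le\min\{1,\lambda(Q)\}$, then
\[
  \hhat(Q)\ge c\,\lambda^{2+1/\gamma}\bigl(\log(2/\lambda)\bigr)^{-2}.
\]
\end{theorem}

The exponent does not grow with~$g$ because, at a place where $Q$
reduces to~$O$, all multiples of~$Q$ lie on a single analytic curve in
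the formal group. Ramification supplies suitable points~$Q$, namely
differences of conjugates of~$P$, and this gives part~(a).

Several ingredients are classical. Bounding a height from below by a
discriminant goes back to Mahler and to Silverman~\cite{Silverman}. We
use Laurent's interpolation determinants~\cite{Laurent}, estimated
$p$-adically in the spirit of~\cite{BL}, and the zero estimate of
Masser and W\"ustholz~\cite{MWzero}. Our sections are an iterated form
of the stretched embeddings used in~\cite{DavidHindry}. Parts~(b)
and~(c) rest on Masser's counting theorem, which
Galateau and Mah\'e first combined with Kummer theory in the elliptic
case. To reach higher dimensions, we use a shortest vector of the
Mordell--Weil lattice in~(b) and a well chosen block of conjugates
in~(c).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}
\label{section:notation}

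Throughout, $F$ denotes a finite extension of~$K$ inside~$\Kbar$, and
$v$ denotes a place of~$F$.

\begin{list}{}{\setlength{\labelwidth}{3.5em}\setlength{\labelsep}{1em}
\setlength{\leftmargin}{4.5em}}
\item[$G_F$] the group $\Gal(\Kbar/F)$.
\item[$|\cdot|_v$] the absolute value at~$v$ that restricts to a
standard absolute value on~$\QQ$.
\item[$n_v$] the weight $[F_v:\QQ_v]/[F:\QQ]$.
\item[$\Ocal_v$] the valuation ring of the completion~$F_v$, for $v$
finite.
\item[$h$] the absolute logarithmic Weil height on projective space.
\item[$g$] the dimension of~$A$.
\item[$\|P\|$] the number $\hhat(P)^{1/2}$. This is a Galois invariant
Euclidean norm on $A(\Kbar)\otimes\RR$.
\item[$\Scal$] a finite set of primes of~$K$ containing those of bad
reduction. In the introduction it consists of exactly those primes.
\item[$\Acal$] the abelian scheme over $\Ocal_{K,\Scal}$ with generic
fiber~$A$.
\end{list}

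A place of~$F$ is \emph{good} if it is finite and does not lie
above~$\Scal$. At a good place we have $A(F_v)=\Acal(\Ocal_v)$, and
for $O\ne Q\in A(F)$ we set
\begin{align*}
  \lambda_v(Q)&=\max\bigl\{-\log|\varpi|_v :
     \varpi\in\Ocal_v,\ Q\equiv O \bmod\varpi\bigr\}\ge0,\\
  \lambda(Q)&=\sum_{v\text{ good}}n_v\lambda_v(Q).
\end{align*}
The number $\lambda(Q)$ does not depend on the choice of~$F$.

The constants $c_1,c_2,\ldots$ and those implied by $\ll$ and $\gg$
are positive and depend only on $A$, $K$, $\Lcal$ and~$\Scal$, unless
we say otherwise.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two reduction steps}
\label{section:reduction}

Call a point \emph{stable} if its conjugates over~$K$ are pairwise
distinct modulo torsion.

\begin{lemma}
\label{lemma:trace}
Let $P\in A(\Kbar)$, and put $D=[K(P):K]$ and $n=[K_P:K]$. Then
$G_{K_P}$ is the stabilizer of the class of~$P$ modulo torsion.
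Moreover, there is a stable point $P^*$ with
\[
  K(P^*)=K_P\qquad\text{and}\qquad \hhat(P)=(n/D)^2\hhat(P^*).
\]
\end{lemma}

\begin{proof}
Let $H\subset G_K$ be the stabilizer of the class of~$P$. It contains
the stabilizer of $mP$ for every $m\ge1$. Conversely, the points
$\sigma P-P$ with $\sigma\in H$ form a finite set of torsion points,
so $H$ fixes some~$mP$. Hence $H=G_{K_P}$.

Let $P^*$ be the trace of~$P$ from $K(P)$ to~$K_P$. It is fixed
by~$H$ and is congruent to $(D/n)P$ modulo torsion. Thus $H$ is the
stabilizer both of~$P^*$ and of its class, and the height formula
follows.
\end{proof}

\begin{proposition}
\label{proposition:simple}
It suffices to prove Theorem~\ref{theorem:gcd} and parts
\textup{(b)} and \textup{(c)} of Theorem~\ref{theorem:main} when $A$
is geometrically simple and all its endomorphisms are defined
over~$K$. One may also choose $\Lcal$ freely.
\end{proposition}

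\begin{proof}
Any two canonical heights attached to symmetric ample bundles have
bounded ratio, which proves the last assertion. Over a fixed finite
extension $K'/K$ there is an isogeny
\[
  (\phi_1,\ldots,\phi_t):A\longrightarrow A_1\times\cdots\times A_t,
\]
where each $A_i$ is geometrically simple, has dimension at
least~$\gamma$, and has all its endomorphisms defined over~$K'$. If
$P$ is nontorsion, then so is some $\phi_i(P)$, and
$\hhat_{A_i}(\phi_i(P))\ll\hhat(P)$.

The degree of $\phi_i(P)$ over~$K'$ is at most~$D$. If $P\in A(L)$
with $L/K$ Galois, then $\phi_i(P)\in A_i(LK')$, and $\Gal(LK'/K')$
is a subgroup of $\Gal(L/K)$. This deals with (b) and~(c). Finally,
$A_i$ has good reduction at every good place, and there $\phi_i$
extends to the abelian schemes. So
$\lambda_v(\phi_i(P))\ge\lambda_v(P)$, which deals with
Theorem~\ref{theorem:gcd}.
\end{proof}

From now on, except in Section~\ref{section:ramified}, we assume that
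$A$ is as in Proposition~\ref{proposition:simple}. The bundle~$\Lcal$
extends to a relatively ample bundle on~$\Acal$. After replacing it by
a power, we may choose nonzero sections $x_0,\ldots,x_N$ that define a
closed immersion
\[
  \Acal\longrightarrow\PP^N_{\Ocal_{K,\Scal}}.
\]
The functions $x_i/x_0$ generate $\Kbar(A)$, which has degree~$4^g$
over $[2]^*\Kbar(A)$. Composing with a Veronese embedding, we may
therefore assume that they span this extension as a vector space. Fix
$I\subset\{0,\ldots,N\}$ such that $(x_a/x_0)_{a\in I}$ is a basis.
With respect to our embedding, $h=\hhat+O(1)$ on~$A(\Kbar)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An interpolation determinant}
\label{section:determinant}

Let $J\ge1$ be an integer, and put
\[
  r=4^{gJ},\qquad d=1+4+\cdots+4^{J-1}<4^J=r^{1/g}.
\]
For $\bfa=(a_0,\ldots,a_{J-1})\in I^J$ let
\[
  s_\bfa=\bigotimes_{j=0}^{J-1}[2^j]^*x_{a_j}.
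\]
Since $\Lcal$ is symmetric, these are $r$ sections of a bundle
isomorphic to~$\Lcal^{\otimes d}$. They are linearly independent
over~$\Kbar$. Indeed, by the tower law the functions
$\prod_j[2^j]^*(x_{a_j}/x_0)$ form a basis of $\Kbar(A)$ over
$[2^J]^*\Kbar(A)$.

Given $\bfR=(R_1,\ldots,R_r)\in A(F)^r$, choose homogeneous
coordinates $x_i(2^jR_k)\in F$ for the points~$2^jR_k$, and form
\[
  \Dcal(\bfR)=\det\Bigl(\prod_{j=0}^{J-1}x_{a_j}(2^jR_k)
  \Bigr)_{\bfa\in I^J,\;1\le k\le r}.
\]
If $\Dcal(\bfR)\ne0$, the numbers
\[
  \delta_v(\bfR)=-\log|\Dcal(\bfR)|_v
  +\sum_{k=1}^r\sum_{j=0}^{J-1}\log\max_i|x_i(2^jR_k)|_v
\]
do not depend on the choice of coordinates.

\begin{lemma}
\label{lemma:product}
If $\Dcal(\bfR)\ne0$ and $T$ is any set of places of~$F$, then
\[
  \sum_{v\in T}n_v\delta_v(\bfR)
  \le r^{1/g}\sum_{k=1}^r\hhat(R_k)+c_1r\log r .
\]
\end{lemma}

\begin{proof}
By the product formula, the sum over all places equals
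\[
  \sum_{k,j}h(2^jR_k)=d\sum_k\hhat(R_k)+O(rJ).
\]
Expanding the determinant shows that $\delta_v(\bfR)\ge0$ for
finite~$v$ and that $\delta_v(\bfR)\ge-\log r!$ for archimedean~$v$.
So the places outside~$T$ contribute at least $-r\log r$. As
$J\le\log r$, the lemma follows.
\end{proof}

\begin{remark}
Monomials of degree~$d$ in the~$x_i$ would give an error term of order
$rd$ in place of $r\log r$. This is the reason for using the
sections~$s_\bfa$.
\end{remark}

The next lemma is a simple case of the zero estimates
of~\cite{MWzero}, and we include the short proof. Let $c_2$ be the
intersection number~$(\Lcal^g)$. For $\Sigma\subset A(F)$, let
$\Sigma(k)$ be the set of sums of $k$ elements of~$\Sigma$, with
$\Sigma(0)=\{O\}$.

\begin{lemma}
\label{lemma:zero}
Let $\Sigma\subset A(F)$ be a finite set containing~$O$ whose elements
are pairwise distinct modulo torsion. If $\#\Sigma>c_2r$, then
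$\Dcal(\bfR)\ne0$ for some $\bfR\in\Sigma(g)^r$.
\end{lemma}

\begin{proof}
Otherwise a nontrivial linear combination of the~$s_\bfa$ vanishes
on~$\Sigma(g)$. It is a nonzero section of~$\Lcal^{\otimes d}$. Let
$\Theta$ be its zero set, and put
\[
  Z_k=\bigcap_{S\in\Sigma(k)}(\Theta-S)\qquad(0\le k\le g).
\]
Then $\Theta=Z_0\supset Z_1\supset\cdots\supset Z_g\ni O$, so
$\dim Z_k=\dim Z_{k+1}$ for some $k<g$. Let $V$ be a component
of~$Z_{k+1}$ of this dimension. For $S\in\Sigma$, the translate $V+S$
lies in~$Z_k$ and is therefore a component of~$Z_k$. The stabilizer
of~$V$ is finite because $A$ is simple, so these translates are
distinct.

For a closed set~$Z$, consider the sum of $d^{\dim Y}\deg_\Lcal Y$
over its irreducible components~$Y$. By B\'ezout's theorem this sum
does not increase when $Z$ is intersected with a translate
of~$\Theta$. Starting from $Z=A$, we find that $Z_k$ has at most
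$c_2d^g\le c_2r$ components. This contradicts $\#\Sigma>c_2r$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Multiples of a point in the formal group}
\label{section:formal}

For $r$ arbitrary points at a given small distance from the origin,
Taylor expansion gives a lower bound for $\delta_v$ of order
$r^{1+1/g}$. For multiples of one point the order is~$r^2$, as it
would be on a curve.

\begin{lemma}
\label{lemma:differences}
Let $O\ne Q\in A(F)$, let $m_1,\ldots,m_r\ge0$ be integers, and put
$\bfR=(m_1Q,\ldots,m_rQ)$. If $\Dcal(\bfR)\ne0$, then
\[
  \delta_v(\bfR)\ge\frac{r(r-1)}2\,\lambda_v(Q)
  \qquad\text{for every good place $v$.}
\]
\end{lemma}

\begin{proof}
We may assume that $\lambda_v(Q)=-\log|\varpi|_v>0$. The completion of
$\Acal_{\Ocal_v}$ along the zero section has coordinate ring
$\Ocal_v[[z]]$, where $z=(z_1,\ldots,z_g)$, and it carries a formal
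group law~$\oplus$. The point~$Q$ has coordinates
$z(Q)\in(\varpi\Ocal_v)^g$.

Choose $i$ such that $x_i$ does not vanish at the origin of the
special fiber. The functions
\[
  f_\bfa=\prod_{j=0}^{J-1}[2^j]^*(x_{a_j}/x_i)
\]
then have expansions in $\Ocal_v[[z]]$. Normalizing coordinates by
$x_i=1$, we get
\[
  \delta_v(\bfR)=-\log\bigl|\det\bigl(f_\bfa(m_kQ)\bigr)\bigr|_v .
\]

Consider the $\Ocal_v$-linear operator
\[
  (\nabla f)(z)=f\bigl(z\oplus z(Q)\bigr)-f(z)
\]
on $\Ocal_v[[z]]$. Since $z\oplus z(Q)\equiv z\bmod\varpi$, the image
of~$\nabla$ lies in $\varpi\Ocal_v[[z]]$. Hence the image
of~$\nabla^l$ lies in $\varpi^l\Ocal_v[[z]]$. Newton's interpolation
formula reads
\[
  f_\bfa(mQ)=\bigl((1+\nabla)^mf_\bfa\bigr)(0)
  =\sum_{l\ge0}\binom ml(\nabla^lf_\bfa)(0).
\]
By the Cauchy--Binet formula, our determinant is thus an integral
linear combination of the determinants
\[
  \det\bigl((\nabla^{l_k}f_\bfa)(0)\bigr)_{\bfa,k},
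  \qquad 0\le l_1<\cdots<l_r.
\]
Each of these is divisible by $\varpi^{l_1+\cdots+l_r}$, and so by
$\varpi^{r(r-1)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:gcd}]
Let $J\ge1$ be the least integer such that $r=4^{gJ}$ satisfies
$r\lambda\ge8c_1\log r$. Then
\[
  r\ll\lambda^{-1}\log(2/\lambda).
\]
Apply Lemma~\ref{lemma:zero} to $\Sigma=\{mQ:0\le m\le c_2r\}$. We
obtain integers $0\le m_k\le gc_2r$ with
$\Dcal(m_1Q,\ldots,m_rQ)\ne0$. Lemmas~\ref{lemma:differences}
and~\ref{lemma:product}, with $T$ the set of good places, give
\[
  \frac{r^2\lambda}4\le\frac{r(r-1)}2\lambda(Q)
  \le r^{1+1/g}(gc_2r)^2\hhat(Q)+c_1r\log r.
\]
The last term is at most $r^2\lambda/8$. Therefore
\[
  \hhat(Q)\gg\lambda r^{-1-1/g}
  \gg\lambda^{2+1/g}\bigl(\log(2/\lambda)\bigr)^{-1-1/g},
\]
which implies the stated bound.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
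\section{Proof of the main theorem in the ramified case}
\label{section:ramified}

In this section $A$ is arbitrary, and $\Scal$ is its set of primes of
bad reduction.

\begin{lemma}
\label{lemma:discriminant}
Let $P$ be a stable point with conjugates $P_1,\ldots,P_n$ over~$K$.
Then
\[
  \sum_{i\ne j}\lambda(P_i-P_j)\ge\frac{\log\Delta(P)}{[K:\QQ]}.
\]
\end{lemma}

\begin{proof}
Let $L=K(P)=K_P$, let $\mathfrak d$ be the discriminant of $L/K$, and
let $F$ be the Galois closure of $L/K$. Fix a good place~$v$ of~$F$,
lying above the prime~$\gp$ of~$K$. The $n$ embeddings $L\to F_v$
over~$K$ correspond to the $K_\gp$-embeddings $L_w\to F_v$, as $w$
runs over the places of~$L$ above~$\gp$.

For each such~$w$, write $\Ocal_w=\Ocal_\gp[\theta]$, which is possible
by \cite[Chapter~III, \S6]{Serre}. Two distinct embeddings
$\iota,\iota'$ of~$L_w$ agree on~$\Ocal_w$ modulo
$\iota\theta-\iota'\theta$. Since $P\in\Acal(\Ocal_w)$, it follows
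that
\[
  \lambda_v(\iota P-\iota'P)\ge-\log|\iota\theta-\iota'\theta|_v .
\]
The product of $\iota\theta-\iota'\theta$ over all ordered pairs
$\iota\ne\iota'$ generates the discriminant of $L_w/K_\gp$. Summing
over these pairs and over~$w$, and using $\lambda_v\ge0$ for the
remaining pairs of conjugates, we get
\[
  \sum_{i\ne j}\lambda_v(P_i-P_j)\ge-\log|\mathfrak d|_v .
\]
Now multiply by~$n_v$ and sum over the good places.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}\textup{(a)}]
Let $P^*$ and $n$ be as in Lemma~\ref{lemma:trace}, so that
$\Delta(P^*)=\Delta(P)\ge2$. By Lemma~\ref{lemma:discriminant}, some
difference~$Q$ of two distinct conjugates of~$P^*$ satisfies
$\lambda(Q)\ge\lambda$, where
\[
  \lambda=\frac1{[K:\QQ]}\min\Bigl\{1,\frac{\log\Delta(P)}{n^2}\Bigr\}.
\]
The point~$Q$ is nontorsion because $P^*$ is stable. We also have
$\hhat(Q)\le4\hhat(P^*)$ and $\log(2/\lambda)\ll\log2D$. Put
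$\nu=2+1/\gamma$. Theorem~\ref{theorem:gcd} gives
\[
  \hhat(P)=\frac{n^2}{D^2}\hhat(P^*)
  \gg\frac{n^2}{D^2}\cdot\frac{\lambda^\nu}{(\log2D)^2}
  \ge\frac{(n\lambda/D)^\nu}{(\log2D)^2}.
\]
Since $1\le n\le D$, we have
\[
  \frac{n\lambda}D
  \gg\min\Bigl\{\frac nD,\frac{\log\Delta(P)}{nD}\Bigr\}
  \ge\frac{\min\{D,\log\Delta(P)\}}{D^2},
\]
and part~(a) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Counting small points}
\label{section:counting}

We return to the assumptions made at the end of
Section~\ref{section:reduction}. The other two parts of
Theorem~\ref{theorem:main} use the following form of Masser's counting
theorem~\cite{Masser,MasserLetter}. It is not new, but the determinant
of Section~\ref{section:determinant} gives a quick proof.

\begin{theorem}[Masser]
\label{theorem:count}
Let $E=[F:K]$. The points $P\in A(F)$ with $\hhat(P)\le c_3/E$ lie in
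at most $c_4(E\log2E)^g$ classes modulo torsion.
\end{theorem}

\begin{proof}
Fix an embedding $\Kbar\subset\CC$, and let $w$ be the induced place
of~$F$. On the universal cover $\CC^g$ of $A(\CC)$, the sections~$x_i$
are given by normalized theta functions~$\vartheta_i$, which satisfy
\[
  -c_5\le\log\max_i|\vartheta_i(z)|\le c_5(1+|z|^2).
\]
The entire functions $f_\bfa(z)=\prod_j\vartheta_{a_j}(2^jz)$ are
therefore bounded by $\exp(2c_54^J)$ on the unit ball.

Suppose that $\Dcal(\bfR)\ne0$ and that each $R_k$ has a
logarithm~$z_k$ with $|z_k|\le\eta<1$. By Taylor expansion, the order
of vanishing of $t\mapsto\det(f_\bfa(tz_k))$ at $t=0$ is at least the
sum of the degrees of some $r$ distinct monomials in $g$ variables. At
most $r/2$ monomials have degree less than $4^J/2$, so this order is
at least $r4^J/4$. The Schwarz lemma on the disc $|t|\le1/\eta$ gives
\[
  \delta_w(\bfR)\ge\tfrac14r4^J\log(1/\eta)-r\log r-2c_5r4^J-c_5rJ.
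\]
As $\log r\le g4^J$, we can fix $\eta$, independently of $J$ and~$F$,
so that the right-hand side is at least~$r4^J$.

Let $J\ge1$ be least with $4^J\ge2c_1[F:\QQ]\log r$. Then
$r\ll(E\log2E)^g$. Since $n_w\ge1/[F:\QQ]$,
Lemma~\ref{lemma:product} with $T=\{w\}$ shows that
\begin{equation}
\label{equation:onelarge}
  \max_k\hhat(R_k)\ge\frac1{2[F:\QQ]}.
\end{equation}

Cover $A(\CC)$ by the images of $c_6$ balls of diameter $\eta/g$.
Suppose that $A(F)$ contains more than $c_2c_6r$ points of height at
most $1/(9g^2[F:\QQ])$ that are distinct modulo torsion. More than
$c_2r$ of them lie in the image of one ball. Subtracting one of these
from each of them gives a set~$\Sigma$ to which Lemma~\ref{lemma:zero}
applies. Every point of $\Sigma(g)$ has a logarithm of norm at
most~$\eta$ and has height at most $4/(9[F:\QQ])$. This
contradicts~\eqref{equation:onelarge}.
\end{proof}

\begin{corollary}
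\label{corollary:rank}
If $P_1,\ldots,P_b\in A(F)$ are linearly independent over~$\ZZ$ and
$E=[F:K]$, then
\[
  \max_i\hhat(P_i)\gg E^{-1-3g/b},
\]
where the implied constant also depends on~$b$.
\end{corollary}

\begin{proof}
Let $B$ be the least positive integer with $B^b>c_4(E\log2E)^g$, so
that $B^2\ll E^{3g/b}$. One of the $B^b$ points $\sum m_iP_i$ with
$0\le m_i<B$ has height greater than $c_3/E$. Its height is at most
$b^2B^2\max_i\hhat(P_i)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem in the Galois case}
\label{section:galois}

If a shortest vector of the Mordell--Weil lattice has many conjugates
modulo torsion, their combinations are too numerous for
Theorem~\ref{theorem:count}. If it has few, we use Kummer theory. The
second case relies on two known theorems.

\begin{theorem}[Serre; see {\cite[Th\'eor\`eme~3]{Wintenberger}}]
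\label{theorem:serre}
There is an integer $e=e(A,K)\ge1$ such that, for every
$u\in\hat\ZZ^*$, some element of~$G_K$ acts on $A(\Kbar)_\tors$ as
multiplication by~$u^e$.
\end{theorem}

If $m$ has $\omega(m)$ distinct prime factors, the number of $e$th
powers in $(\ZZ/m\ZZ)^*$ is at least
\begin{equation}
\label{equation:powers}
  \varphi(m)(2e)^{-\omega(m)}\gg m^{2/3}.
\end{equation}

\begin{theorem}[Masser--W\"ustholz \cite{MWisog}; see also
{\cite[Th\'eor\`eme~1.4]{GRisog}}]
\label{theorem:isogeny}
There is a constant $\kappa=\kappa(g)>0$ with the following property.
If an abelian variety $A'/F$ is isogenous to~$A$ over~$F$, then there
is an isogeny $A'\to A$ of degree $\ll[F:K]^\kappa$.
\end{theorem}

\begin{lemma}
\label{lemma:annihilator}
Let $U\subset A(\Kbar)$ be a finite subgroup that is preserved
by~$G_F$. Then there is an isogeny $\beta\in\End(A)$ with $\beta(U)=0$
and
\[
  \hhat(\beta P)\ll[F:K]^\kappa\,\#U\cdot\hhat(P)
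  \qquad\text{for all $P\in A(\Kbar)$.}
\]
\end{lemma}

\begin{proof}
Compose $A\to A/U$ with an isogeny given by
Theorem~\ref{theorem:isogeny}. This gives $\alpha\in\End(A)$ with
$\alpha(U)=0$ and $1\le\deg\alpha\ll[F:K]^\kappa\#U$.

Let $t$ be the rank of $\End(A)$. On the division algebra
$\End(A)\otimes\QQ$, both the degree and the determinant of right
multiplication are powers of the reduced norm
\cite[\S19]{Mumford}. Comparing homogeneities, we see that the lattice
$\End(A)\alpha$ has index $(\deg\alpha)^{t/2g}$ in $\End(A)$. By
Minkowski's theorem it contains an element $\beta\ne0$ whose
coordinates in a fixed basis of $\End(A)$ are
$\ll(\deg\alpha)^{1/2g}$. This $\beta$ kills~$U$, and it is an isogeny
because $A$ is simple. The triangle inequality gives
$\|\beta P\|\ll(\deg\alpha)^{1/2g}\|P\|$, which suffices.
\end{proof}

\begin{proposition}
\label{proposition:kummer}
Let $L/K$ be Galois of degree~$E$, let $R\in A(L)$ be nontorsion, and
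let $n=[K_R:K]$. Then, with $\kappa'=\kappa+3g+4$,
\[
  \hhat(R)\gg n^{-\kappa'}E^{-3/4}.
\]
\end{proposition}

\begin{proof}
Put $F=K_R$ and $W=A(L)_\tors$. The group $W$ is finite and is
preserved by~$G_K$. Let $m$ be its exponent, and let
$\Gamma_F\subset\Gamma_K$ be the images of $G_F$ and~$G_K$ in
$\Aut(W)$. By Theorem~\ref{theorem:serre}, $\Gamma_K$ contains the
group~$Z$ of $e$th powers in $(\ZZ/m\ZZ)^*$.

We first move $R$ into $A(F(W))$. For $\sigma\in\Gal(L/F)$ we have
$\sigma R-R\in W$ by Lemma~\ref{lemma:trace}. On the normal subgroup
$\Gal(L/F(W))$, the map $\tau\mapsto\tau R-R$ is a homomorphism. It
sends $\sigma\tau\sigma^{-1}$ to $\sigma(\tau R-R)$, so its image~$U$
is preserved by~$G_F$. By~\eqref{equation:powers},
\[
  \#U\le[L:F(W)]\le E/\#Z\ll Em^{-2/3}.
\]
The group~$U$ is killed by~$[m]$, and also by the isogeny of
Lemma~\ref{lemma:annihilator}. We have
\[
  \min\{n^\kappa\#U,\,m^2\}\le(n^\kappa\#U)^{3/4}m^{1/2}
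  \ll n^\kappa E^{3/4}.
\]
Applying the better of the two isogenies to~$R$, we obtain a
nontorsion point~$R'$ with
\begin{equation}
\label{equation:Rprime}
  \hhat(R')\ll n^\kappa E^{3/4}\hhat(R).
\end{equation}
All endomorphisms are defined over~$K$. Hence $R'\in A(F(W))$, and
$\sigma R'-R'\in W$ for every $\sigma\in\Gal(F(W)/F)=\Gamma_F$.

Next we descend to~$F$, using the argument of Sah's lemma. Let
$z\in Z\cap\Gamma_F$ act on~$W$ as the integer~$u$. Then $z$ is
central in~$\Gamma_F$, so for every $\sigma\in\Gamma_F$,
\[
  (\sigma-1)(z-u)R'=(z-u)(\sigma-1)R'=O.
\]
Thus $(z-u)R'\in A(F)$, and therefore $(u-1)R'\in A(F)+W$. We also
have $mR'\in A(F)$. Let $m_0$ be the greatest common divisor of~$m$
and all these integers $u-1$. Then
\[
  m_0R'\in A(F)+W.
\]
The group $Z\cap\Gamma_F$ has index at most~$n$ in~$Z$ and is trivial
modulo~$m_0$. So $(\ZZ/m_0\ZZ)^*$ contains at most $n$ elements that
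are $e$th powers, and \eqref{equation:powers} gives $m_0^2\ll n^3$.
Corollary~\ref{corollary:rank} with $b=1$ now yields
\[
  \hhat(R')\gg m_0^{-2}n^{-1-3g}\gg n^{-4-3g}.
\]
Together with~\eqref{equation:Rprime}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}\textup{(b)}]
Let $E=[L:K]$, and let $R$ have the least height among the nontorsion
points of $A(L)$. It is enough to show that $\hhat(R)\gg1/E$. Put
$n=[K_R:K]$. If $n^{4\kappa'}\le E$, this follows from
Proposition~\ref{proposition:kummer}.

Suppose instead that $n^{4\kappa'}>E$, so in particular $n\ge2$. Then
there is an integer $k\ge1$, depending only on $g$, $\kappa'$
and~$c_4$, such that
\[
  n^k>c_4E^{2g}\ge c_4(E\log2E)^g.
\]
Let $\Omega$ be a set of $n$ conjugates of~$R$ that are distinct
modulo torsion. They lie in $A(L)$ because $L/K$ is Galois. By the
minimality of~$R$, any two of them are at distance at least $\|R\|$.

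We claim that the $n^k$ points
\[
  S_0+4S_1+\cdots+4^{k-1}S_{k-1},\qquad S_i\in\Omega,
\]
are distinct modulo torsion. Indeed, if $i$ is the largest index at
which two such sums differ, then their difference has norm at least
\[
  4^i\|R\|-2\|R\|\frac{4^i-1}{3}>0.
\]
All these points have height at most $16^k\hhat(R)$. By
Theorem~\ref{theorem:count} we must have $16^k\hhat(R)>c_3/E$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completion of the proof: the solvable case}
\label{section:solvable}

The Galois closure of a solvable extension of degree~$D$ can have
degree exponential in~$D$, so part~(c) does not follow from part~(b).
We will find many independent conjugates in a much smaller field.

\begin{theorem}[P\'alfy \cite{Palfy}, Wolf \cite{Wolf}]
\label{theorem:palfy}
A solvable primitive permutation group of degree~$m$ has order at
most $m^{3.244}$.
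\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:main}\textup{(c)}]
Since $13/4\ge2$, Lemma~\ref{lemma:trace} allows us to assume that $P$
is stable. Let $G$ be the Galois group of the Galois closure of
$K(P)/K$. Choose subgroups
\[
  G_0\subset G_1\subset\cdots\subset G_t=G,
\]
each maximal in the next, with $G_0$ the stabilizer of~$P$. Let $B_i$
be the orbit $G_iP$. Put $b=2000g$ and $s=3^{b^2}$.

Suppose that $B_i$ generates a lattice of rank $\rho<b$ modulo
torsion. The group $G_i$ acts on this lattice through a finite
subgroup of $\GL_\rho(\ZZ)$, which injects into
$\GL_\rho(\ZZ/3\ZZ)$. As $P$ is stable, it follows that $\#B_i\le s$.
If this happens for $i=t$, then $D\le s$, and
Corollary~\ref{corollary:rank} applied to the single point~$P$
finishes the proof.

Otherwise, let $i$ be the least index such that $B_i$ contains $b$
independent points $P_1,\ldots,P_b$. Then $i\ge1$ and
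$\#B_{i-1}\le s$. Put $m=[G_i:G_{i-1}]$, and let $H$ be the kernel of
the primitive action of~$G_i$ on $G_i/G_{i-1}$. By
Theorem~\ref{theorem:palfy},
\[
  [G:H]\le\frac Dm\cdot m^{3.244}\le D^{3.244}.
\]
The group~$H$ preserves each of the sets $\sigma B_{i-1}$ with
$\sigma\in G_i$, so its orbits in~$B_i$ have at most $s$ elements.
Hence
\[
  [K(P_1,\ldots,P_b):K]\le s^bD^{3.244}.
\]
The points $P_j$ all have the same height as~$P$, so
Corollary~\ref{corollary:rank} gives
\[
  \hhat(P)\gg D^{-3.244\,(1+3/2000)}\ge D^{-13/4}.
\]
This completes the proof of Theorem~\ref{theorem:main}.
\end{proof}

\begin{remark}
Suppose that $A/K$ has good reduction everywhere. By
Lemma~\ref{lemma:trace} and Theorem~\ref{theorem:main}(a), a height
gap for~$A$ over the maximal extension of~$K$ unramified at all finite
places would give $\hhat(P)\gg D^{-4-2/\gamma}(\log2D)^{-2}$ for every
nontorsion point. We have not been able to prove such a gap. For the
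multiplicative group, the corresponding gap is deduced in~\cite{JT}
from a spectral height inequality that is assumed there.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
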